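\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\rm\bfseries{Remark}}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}

\begin{document}

\title[Subgroups generated by powers]{On subgroups generated by powers in automatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wise asked whether any two elements of a CAT(0) group, or of an automatic group, have powers which commute or generate a free group. We give a negative answer for automatic groups and for cocompactly cubulated groups. Our first example is a torsion-free cocompact lattice in a product of two trees. It has elements $a,b$ such that, for all non-zero $m,n$, the group $\langle a^m,b^n\rangle$ contains $F_2\times F_2$ and is not residually finite. Our second example is an $\widetilde A_2$-lattice, which is both biautomatic and linear. We also construct a finitely presented torsion-free group in which Wise's alternative holds, but with no uniform exponent, answering a question of Hagen, Martin and Sartori.
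\end{abstract}

\maketitle

\section{Introduction and statements}

This paper is about the relations which can persist between two elements of a non-positively curved group when they are replaced by arbitrarily high powers. We write $F_2$ for the free group of rank two and $\F_q$ for the field with $q$ elements. Two elements $g,h$ have \emph{commuting powers} if $g^m$ commutes with $h^n$ for some non-zero $m,n$.

\begin{defn}
A group $G$ satisfies the \emph{power alternative} if for all $g,h\in G$ there exists $D\geq 1$ such that $g^D$ and $h^D$ either commute or generate a copy of $F_2$. The alternative is \emph{uniform} if a single $D$ works for all pairs.
\end{defn}

The power alternative holds in right angled Artin groups, with $D=1$ (Baudisch \cite{Bau}), in mapping class groups (McCarthy \cite{McC}) and in hyperbolic groups (Gromov \cite{Gro}). Hagen, Martin and Sartori \cite{HMS} recently proved it for free-by-cyclic groups and for many Artin groups. There are also results for more than two elements. Suitable powers generate a right angled Artin group in the case of the standard generators of an Artin group (Crisp and Paris \cite{CP}), of Dehn twists along sparse families of curves (Funar \cite{Fun}), and of much more general families of mapping classes (Koberda \cite{Kob}).

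The following question of Wise appears in Bestvina's problem list (\cite{Bes}, Question 2.7).

\begin{quest}\label{wise}
Suppose that $G$ acts properly and cocompactly on a CAT(0) space, or that $G$ is automatic. Does $G$ satisfy the power alternative?
\end{quest}

Leary and Minasyan (\cite{LM}, Example 9.4) found a CAT(0) counterexample, acting on the product of a Euclidean plane and a tree. Their group is not biautomatic. To our knowledge the question has remained open for automatic groups, for biautomatic groups and for cocompactly cubulated groups.

The basic undecided case, recorded as open in (\cite{HMS}, Section 1.2), is that of cocompact lattices in a product of two trees. The difficulty comes from the \emph{anti-tori} discovered by Wise \cite{Wise}. These are pairs formed by a horizontal and a vertical element with no commuting powers. Rattaggi \cite{Rat} showed that an anti-torus need not generate a free group. I.~Bondarenko and N.~Bondarenko \cite{BB} found anti-tori $a,b$, in quaternionic lattices of characteristic $p$, for which no group $\langle a^{p^k},b^{p^k}\rangle$ is free. A counterexample to Question \ref{wise} requires relations for every exponent.

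The first result of this paper provides them.

\begin{defn}\label{gamma}
For an odd prime $p$ set
\[ \Gamma_p=\langle a_x,\ b_y \ \ (x,y\in\F_p)\mid b_ya_x=a_{x+y}b_{x-y}\rangle. \]
The \emph{horizontal} subgroup $A$ is generated by the $a_x$, and the \emph{vertical} subgroup $B$ by the $b_y$. We put $a=a_0$ and $b=b_1$.
\end{defn}

\begin{thm}\label{main}
The group $\Gamma_p$ is torsion-free and acts simply transitively on the vertices of a product of two $2p$-regular trees. Moreover:
\begin{enumerate}
\item The elements $a$ and $b$ have no commuting powers.
\item If $u\in A$ and $v\in B$ have no commuting powers, then $\langle u,v\rangle$ contains $F_2\times F_2$ and is not residually finite.
\end{enumerate}
In particular, for all non-zero $m,n$ the group $\langle a^m,b^n\rangle$ is neither abelian nor free.
\end{thm}

Fundamental groups of finite non-positively curved square complexes are biautomatic \cite{GS}, and cocompact lattices in products of trees are hierarchically hyperbolic \cite{BHS}. We obtain therefore:

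\begin{cor}
The power alternative fails for cocompact lattices in products of two trees. Hence it fails for cocompactly cubulated groups, for biautomatic groups and for hierarchically hyperbolic groups. In particular Question \ref{wise} has a negative answer for automatic groups.
\end{cor}

The smallest example, $\Gamma_3$, has six generators and nine relations of length four.

\begin{rem}
Groups of this kind are not new. Under the correspondence of Glasner and Mozes \cite{GM} they come from bireversible automata acting affinely on power series. Such automata were constructed by Bondarenko, D'Angeli and Rodaro \cite{BDR}, and by Skipper and Steinberg \cite{SS}, in order to generate lamplighter groups. Bondarenko and Kivva \cite{BK} used one of them to obtain a lattice which is not residually finite. The principle that an unfaithful action on one factor obstructs residual finiteness goes back to Burger and Mozes \cite{BM}. What we add is the behaviour of the subgroups generated by powers.
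\end{rem}

Our approach has parallels with Funar's study \cite{Fun} of power subgroups of mapping class groups, which rests on two mechanisms. In the first one, adapted from \cite{CP}, the group acts on reduced paths, and the last power applied leaves in the path a block of repeated letters by which it can be recognized. This excludes relations. In the second one, powers fall into congruence subgroups of a linear representation.

Both mechanisms are present in $\Gamma_p$, and they compete. A power of $a$ leaves a block, but a power of $b$ lying in a deep congruence subgroup does not disturb it. This puts a conjugate of that power of $b$ back into $B$, where the representation is metabelian, and a relation follows. The next result shows both effects.

\begin{thm}\label{relations}
Let $m,n\geq 1$.
\begin{enumerate}
\item If $p^k>m$ and $N=np^k$, then $(b^{-N}a^{-m}b^Na^m)^p$ commutes with a non-trivial power of $a^m$.
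\item Suppose that $p$ does not divide $n$. Then every non-trivial reduced word $w(\alpha,\beta)$ with $w(a^m,b^n)=1$ has a syllable $\beta^k$ with $|k|\geq m/2$.
\end{enumerate}
\end{thm}

Thus the pairs $(a^n,b^n)$ converge to a free basis, in the space of marked groups, as $n$ tends to infinity through integers prime to $p$. None of them is a free basis.

\vspace{0.2cm}\noindent
The second part of the paper shows that the answer for automatic groups remains negative if one also assumes residual finiteness, or even linearity. Consider
\[ \Lambda=\langle x_i\ \ (i\in\Z/7\Z)\mid x_ix_{i+1}x_{i+3}=1\rangle. \]
This is one of the groups of Cartwright, Mantero, Steger and Zappa \cite{CMSZ}. It is torsion-free, acts simply transitively on the vertices of an $\widetilde A_2$-building, and embeds as a cocompact lattice in $PGL_3(\F_2((t)))$. It is therefore linear, residually finite and CAT(0). Its presentation satisfies the condition $C(3)$--$T(6)$, so that $\Lambda$ is biautomatic \cite{GS}.

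\begin{thm}\label{triangle}
For all non-zero $m,n$ the subgroup $\langle x_0^m,x_1^n\rangle$ of $\Lambda$ is neither abelian nor free.
\end{thm}

\begin{rem}
As in \cite{BB}, a Frobenius endomorphism gives relations whose exponents are powers of the characteristic. The new step is that, for a triangular relation, the quotient of two such relations gives access to all exponents.
\end{rem}

Hagen, Martin and Sartori asked (\cite{HMS}, Section 1.3) whether the power alternative can be non-uniform in a finitely presented group, possibly torsion-free. A short argument based on the Rips construction gives:

\begin{thm}\label{uniform}
There exists a finitely presented torsion-free group which satisfies the power alternative but not the uniform power alternative.
\end{thm}

\begin{rem}
We do not decide whether the power alternative holds in irreducible \emph{arithmetic} lattices in products of trees, such as those of \cite{Rat}. They act faithfully on each factor, so the proof of Theorem \ref{main} does not apply to them.
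\end{rem}

\section{Subgroups generated by powers in a product of two trees}

\subsection{The square complex}

Write $\Gamma=\Gamma_p$. Its presentation complex has one vertex and $p^2$ squares. The four corners of the square $b_ya_x=a_{x+y}b_{x-y}$ carry the following pairs of indices, the horizontal one being listed first:
\[ (x,y),\qquad (x+y,y),\qquad (x,x-y),\qquad (x+y,x-y). \]
They correspond to the four possible orientations of a horizontal and a vertical edge at the vertex. Since $p$ is odd, each of these pairs runs exactly once through $\F_p^2$. Hence the link of the vertex is the complete bipartite graph $K_{2p,2p}$.

We use the following standard consequences (see \cite{BM,Wise}). The groups $A$ and $B$ are free on the given generators. The universal cover is the product $T_A\times T_B$ of their Cayley trees. The group $\Gamma$ is torsion-free, acts on each factor, and acts simply transitively on the vertices of the product. The stabilizer of the base vertex $o_A\in T_A$ is $B$, and the stabilizer of the base vertex $o_B\in T_B$ is $A$. In particular $A\cap B=1$.

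We identify the vertex $uo_A$ with the reduced word $u\in A$, whose length is denoted $|u|$. Then $A$ acts on $T_A$ by left multiplication, while $v\in B$ sends $u$ to the word $u'$ determined by $vu=u'v'$, with $v'\in B$. The same conventions apply to $T_B$.

Recall that a subgroup is \emph{commensurated} if it is commensurable with each of its conjugates.

\begin{lem}\label{basic}
Let $u\in A$ and $v\in B$. The following statements hold, as well as those obtained by exchanging $A$ and $B$.
\begin{enumerate}
\item The subgroup $B$ is commensurated in $\Gamma$.
\item If $u^{-1}vu\in B$, then $|u^{-1}vu|=|v|$.
\item If $u\neq 1$ and $v$ fixes the attracting end of $u$ in $T_A$, then $v$ commutes with a non-trivial power of $u$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $B$ is a vertex stabilizer in a locally finite tree, which gives (1). Since $u$ fixes $o_B$, the element $u^{-1}vu$ moves $o_B$ by exactly $|v|$, which gives (2).

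In (3) the element $v$ fixes point-wise the ray from $o_A$ to the attracting end of $u$. The vertices $u^jo_A$, $j\geq 0$, lie within distance $|u|$ of this ray. Hence $u^{-j}vu^j$ moves $o_A$ by at most $2|u|$, and it moves $o_B$ by $|v|$. Only finitely many elements of $\Gamma$ do so. Thus $u^{-i}vu^i=u^{-j}vu^j$ for some $i\neq j$.
\end{proof}

\subsection{Affine representations and congruences}

A word is \emph{positive} if all its letters have exponent $1$, and \emph{negative} if they all have exponent $-1$. The defining relations of $\Gamma$ can be rewritten in each of the three forms:
\begin{equation}\label{rules}
b_sa_z=a_{z+s}\,b_{z-s},\qquad
b_sa_z^{-1}=a_{2z-s}^{-1}\,b_{z-s},\qquad
a_sb_z=b_{(s-z)/2}\,a_{(s+z)/2}.
\end{equation}
So $B$ permutes the positive words of any given length in $T_A$, and also the negative ones. Likewise $A$ permutes the positive words of any given length in $T_B$.

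Encode an infinite positive or negative word, with successive indices $z_0,z_1,\ldots$, by the series $Z=\sum_i z_it^i\in\F_p[[t]]$. Its prefix of length $j$ corresponds to $Z$ modulo $t^j$. We denote by $\rho_+$ and $\rho_-$ the actions of $B$ on $\F_p[[t]]$ coming from the positive and the negative words of $T_A$. We denote by $\sigma$ the action of $A$ coming from the positive words of $T_B$.

\begin{lem}\label{affine}
These actions are affine:
\begin{gather*}
\rho_+(b_s)Z=\frac{(1+2t)Z+s}{1+t},\qquad
\rho_-(b_s)Z=\frac{(2+t)Z-s}{1+t},\\
\sigma(a_s)Z=\frac{(t-1)Z+s}{2-t}.
\end{gather*}
In particular $\rho_+(B)$ and $\sigma(A)$ are metabelian.
\end{lem}
\begin{proof}
Each rule in \eqref{rules} moves a letter of index $s$ to the right across a letter of index $z$. It leaves behind a letter of index $c_1z+c_2s$ and continues with index $c_3z+c_4s$. The constants $(c_1,c_2,c_3,c_4)$ are respectively
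\[ (1,1,1,-1),\qquad (2,-1,1,-1),\qquad \left(-\tfrac12,\tfrac12,\tfrac12,\tfrac12\right). \]
Let $s_0=s,s_1,\ldots$ be the successive indices of the moving letter, and set $S=\sum_i s_it^i$. Then $S=s+t(c_3Z+c_4S)$. The word left behind is encoded by
\[ c_1Z+c_2S=c_1Z+c_2\,\frac{s+c_3tZ}{1-c_4t}, \]
which gives the three formulas. The affine group of a commutative ring is metabelian.
\end{proof}

We can now find the congruence level of a power of $b$. Observe that the infinite words $aaa\cdots$ and $a^{-1}a^{-1}a^{-1}\cdots$ are both encoded by $Z=0$.

\begin{lem}\label{level}
Let $N\neq 0$ and let $p^k$ be the largest power of $p$ dividing $N$. Let $j\geq 0$.
\begin{enumerate}
\item The element $b^N$ fixes the vertex $a^j$ of $T_A$ if and only if $j<p^k$.
\item If $b^N$ fixes the vertex $a^{-j}$, then $j\leq p^k$.
\end{enumerate}
\end{lem}
\begin{proof}
Set
\[ f=\frac{1+2t}{1+t}=1+t+\cdots,\qquad h=\frac{2+t}{1+t}=2-t+\cdots. \]
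By Lemma \ref{affine} we have $\rho_+(b)Z=fZ+(f-1)/t$ and $\rho_-(b)Z=hZ+1-h$. It follows that
\[ \rho_+(b^N)\,0=\frac{f^N-1}{t},\qquad \rho_-(b^N)\,0=1-h^N. \]
Write $N=p^kN'$. In characteristic $p$ we have $f^N-1=(f^{N'}-1)^{p^k}$, and similarly for $h$. Since $f^{N'}-1=N't+\cdots$, the series $\rho_+(b^N)\,0$ has $t$-adic valuation exactly $p^k-1$. The coefficient of $t$ in $h^{N'}$ is $-N'2^{N'-1}\neq 0$, so $\rho_-(b^N)\,0$ has valuation at most $p^k$.
\end{proof}

Set $K=\ker\rho_+\subset B$ and $L=\ker\sigma\subset A$.

\begin{lem}\label{kernels}
The subgroups $K$ and $L$ are normal in $\Gamma$ and generate their direct product. Every element of $L$ is centralized by a finite index subgroup of $B$.
\end{lem}
\begin{proof}
Let $v\in K$ and $x\in\F_p$. If $u$ is a positive word, possibly empty, then $v$ fixes the vertex $a_xu$, so $a_x^{-1}va_x$ fixes the vertex $u$. Taking $u$ empty shows that $a_x^{-1}va_x\in B$, and the general case shows that it belongs to $K$. By Lemma \ref{basic} (2) it has the same length as $v$.

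Thus conjugation by $a_x$ maps the finite set of elements of $K$ of a given length injectively into itself, and hence onto itself. So $A$ normalizes $K$. As $K$ is normal in $B$, it is normal in $\Gamma$. The same proof applies to $L$.

Since $K\cap L\subset A\cap B=1$, these two normal subgroups commute. Finally, the $B$-conjugates of $\ell\in L$ lie in $A$ and have length $|\ell|$, so there are finitely many of them.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The first assertion was established in Section 2.1.

Suppose that $a^m$ commutes with $b^n$, where we may take $m,n\geq 1$. Then $b^n$ fixes all the vertices $a^{mj}$ of $T_A$, contradicting Lemma \ref{level}. This proves (1).

Let now $u\in A$ and $v\in B$ have no commuting powers, and set $H=\langle u,v\rangle$.

\begin{lem}\label{large}
Both $H\cap K$ and $H\cap L$ are non-abelian free groups.
\end{lem}
\begin{proof}
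Since $T_A$ is locally finite, some power $v^N$, $N\geq 1$, fixes the vertex $u$. Then $c=u^{-1}v^Nu$ belongs to $H\cap B$, and $|c|=|v^N|$ by Lemma \ref{basic} (2).

Two commuting elements of a free group which have the same length are equal or inverse to each other. If $c=v^{\pm N}$, then $u^2$ commutes with $v^N$, which is excluded. Hence $c$ and $v^N$ do not commute, and so they generate a free subgroup of rank two in $H\cap B$.

The second derived subgroup of $\langle c,v^N\rangle$ is a non-abelian free group. It lies in $K$ because $\rho_+(B)$ is metabelian. Thus the subgroup $H\cap K$ of the free group $B$ is non-abelian. Exchanging the roles of $u$ and $v$ gives the claim for $H\cap L$.
\end{proof}

By Lemmas \ref{kernels} and \ref{large}, the group $H$ contains $F_2\times F_2$. This is all that is needed in order to answer Question \ref{wise}.

For the remaining claim we use a theorem from \cite{CKRW}.

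\begin{prop}[Caprace, Kropholler, Reid and Wilson]\label{ckrw}
Let $C$ be a commensurated subgroup of a finitely generated group $H$. If $C$ is closed in the profinite topology of $H$, then some finite index subgroup of $C$ is normal in $H$.
\end{prop}

\noindent{\em End of proof of Theorem \ref{main}.}
Assume that $H$ is residually finite. The centralizer of $u$ in $A$ is cyclic, so by Lemma \ref{large} there is $\ell\in H\cap L$ which does not commute with $u$. Let $B_0$ be the centralizer of $\ell$ in $H\cap B$. It has finite index in $H\cap B$ by Lemma \ref{kernels}, and so it is commensurated in $H$.

Let $C$ be the closure of $B_0$ in the profinite topology of $H$. For $g\in H$, the closure of $B_0\cap gB_0g^{-1}$ has finite index in both $C$ and $gCg^{-1}$. Hence $C$ is commensurated. By Proposition \ref{ckrw} it has a finite index subgroup $C_0$ which is normal in $H$. Note that $v^N\in C_0$ for some $N\geq 1$.

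In a residually finite group centralizers are closed. Therefore $C$ centralizes $\ell$, and the normal subgroup $C_0$ centralizes every $H$-conjugate of $\ell$. In particular $v^N$ commutes with the elements $\ell_j=u^j\ell u^{-j}$ of $A$, and so it fixes the vertices $\ell_j$ of $T_A$.

Since $\ell$ does not commute with $u$, it does not fix the repelling end of $u$. Thus the vertices $\ell u^{-j}$ converge to a different end as $j\to+\infty$, and so the vertices $\ell_j$ converge to the attracting end of $u$. It follows that $v^N$ fixes this end. By Lemma \ref{basic} (3), $u$ and $v$ have commuting powers, which is a contradiction. This proves (2).

The last assertion follows by taking $u=a^m$ and $v=b^n$. \qed

\subsection{Proof of Theorem \ref{relations}}

(1) By Lemma \ref{level} the element $b^N$ fixes the vertex $a^m$. Hence
\[ v=b^{-N}a^{-m}b^Na^m \]
belongs to $B$. Let $e:\Gamma\to\Z$ be the homomorphism with $e(a_x)=0$ and $e(b_y)=1$. By Lemma \ref{affine} the linear part of $\rho_+(v)$ is $f^{e(v)}=1$. So $\rho_+(v)$ is a translation of $\F_p[[t]]$, and $\rho_+(v^p)$ is the identity. In particular $v^p$ fixes the attracting end of $a^m$, and Lemma \ref{basic} (3) applies.

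\vspace{0.2cm}\noindent
(2) We follow the argument of \cite{CP,Fun}, with a long initial block in place of a square. Let $w$ be a non-trivial reduced word all of whose syllables $\beta^k$ satisfy $|k|\leq r$, where $2r+1\leq m$. We must show that $w(a^m,b^n)\neq 1$.

Call a vertex of $T_A$ \emph{marked} if its reduced word begins with $a^{r+1}$ or with $a^{-(r+1)}$. We need two facts.
\begin{itemize}
\item For $j\neq 0$, the element $a^{mj}$ sends unmarked vertices to marked ones. Indeed an unmarked word has the form $a^iu$, where $|i|\leq r$ and $u$ does not begin with $a^{\pm1}$, and we have $|mj+i|\geq r+1$.
\item For $0<|k|\leq r$, the element $b^{nk}$ sends marked vertices to unmarked ones. Indeed the largest power of $p$ dividing $nk$ is at most $r$. By Lemma \ref{level}, $b^{nk}$ sends the prefix $a^{r+1}$ to a different positive word of the same length, and the prefix $a^{-(r+1)}$ to a different negative word of the same length.
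\end{itemize}
After conjugating $w$ by a suitable power of $\alpha$ we can assume that it begins and ends with non-zero powers of $\alpha$. This does not change its syllables $\beta^k$. Applying the syllables one after another to the unmarked vertex $o_A$, we find that $w(a^m,b^n)\,o_A$ is marked. Hence $w(a^m,b^n)\neq 1$. \qed

\section{Subgroups generated by powers in an $\widetilde A_2$-lattice}

\subsection{A power endomorphism}

Denote by $r_i=x_ix_{i+1}x_{i+3}$ the relators of $\Lambda$.

\begin{lem}\label{frobenius}
If $Q$ is a power of $4$, then $x_0^Qx_1^Qx_3^Q=1$ in $\Lambda$.
\end{lem}
\begin{proof}
The relators $r_0$, $r_5$ and $r_4$ give respectively
\[ x_0x_1=x_3^{-1},\qquad x_1x_5=x_6^{-1},\qquad x_5x_0=x_4^{-1}. \]
Using also $r_3$ we find
\[ x_0^{-1}(x_0^2x_1^2x_5^2)x_0=(x_0x_1)(x_1x_5)(x_5x_0)=(x_4x_6x_3)^{-1}=1. \]
Shifting the indices, we obtain $x_j^2x_{j+1}^2x_{j+5}^2=1$ for all $j$.

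Set $\theta(x_i)=x_{-i}^{-2}$. Then $\theta(r_i)^{-1}=x_{-i-3}^2x_{-i-1}^2x_{-i}^2$ is a cyclic permutation of the relation just found, with $j=-i-1$. So $\theta$ defines an endomorphism of $\Lambda$, and $\theta^2(x_i)=x_i^4$. It remains to apply the powers of $\theta^2$ to $r_0$.
\end{proof}

\begin{lem}\label{difference}
If $Q$ and $R$ are powers of $4$, then
\[ x_0^{Q-R}x_1^{Q-R}=x_0^{-R}\,x_3^{R-Q}\,x_0^{R}. \]
\end{lem}
\begin{proof}
The left hand side is $x_0^{-R}(x_0^Qx_1^Q)x_1^{-R}$. Lemma \ref{frobenius} gives $x_0^Qx_1^Q=x_3^{-Q}$ and $x_1^{-R}=x_3^Rx_0^R$.
\end{proof}

\subsection{Powers and a congruence filtration}

We use the representation which underlies the construction of $\Lambda$ as a lattice (see \cite{CMSZ,CS}). Its faithfulness will not be needed.

Write $\F_8=\F_2(\zeta)$, with $\zeta^3=\zeta+1$. Let $\F_8[[\tau]]$ be the ring of skew power series in which $\tau z=z^2\tau$ for $z\in\F_8$. The element $\tau^3$ is central. Let $U$ be the group of series with constant term $1$, and $U_0$ the central subgroup generated by $1+\tau^3$.

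\begin{lem}\label{rep}
The assignment $x_i\mapsto 1+\zeta^i\tau$ defines a homomorphism $\Lambda\to U/U_0$.
\end{lem}
\begin{proof}
The product $(1+\zeta^i\tau)(1+\zeta^{i+1}\tau)(1+\zeta^{i+3}\tau)$ equals
\[ 1+\zeta^i(1+\zeta+\zeta^3)\,\tau+\zeta^{3i}(\zeta^2+\zeta^6+\zeta^7)\,\tau^2+\zeta^{7i+14}\,\tau^3. \]
Since $\zeta^3=\zeta+1$, $\zeta^6=\zeta^2+1$ and $\zeta^7=1$, this is $1+\tau^3$.
\end{proof}

\begin{prop}\label{nocommute}
The elements $x_0$ and $x_1$ have no commuting powers.
\end{prop}
\begin{proof}
Otherwise $x_0^D$ and $x_1^D$ commute for some $D\geq 1$. Replacing $D$ by $2D$ if necessary, we can write $D=QD'$, where $Q$ is a power of $4$ and $D'$ is odd.

We have $(\zeta^i\tau)^3=\tau^3$ and $Q\equiv 1 \pmod 3$, so $(\zeta^i\tau)^Q=\zeta^i\tau^Q$. As the characteristic is $2$, it follows that
\[ g_i:=(1+\zeta^i\tau)^D=(1+\zeta^i\tau^Q)^{D'}\equiv 1+\zeta^i\tau^Q \pmod{\tau^{2Q}}. \]
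Moreover $\tau^Q\zeta=\zeta^2\tau^Q$, and hence
\[ g_0g_1g_0^{-1}g_1^{-1}=1+(g_0g_1-g_1g_0)g_0^{-1}g_1^{-1}\equiv 1+(\zeta^2+\zeta)\,\tau^{2Q}\pmod{\tau^{3Q}}. \]
The elements of $U_0$ have all their coefficients in $\F_2$, whereas $\zeta^2+\zeta\notin\F_2$. So the images of $x_0^D$ and $x_1^D$ in $U/U_0$ do not commute, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{triangle}}

We can assume that $m,n\geq 1$. By Proposition \ref{nocommute} the group $H=\langle x_0^m,x_1^n\rangle$ is not abelian. Suppose that it is free. Then it has rank two, and $x_0^m,x_1^n$ form a basis because $F_2$ is Hopfian.

Choose three powers $R<Q<Q'$ of $4$ which are congruent modulo $mn$. The elements
\[ x_0^{Q-R}x_1^{Q-R}\qquad\mbox{and}\qquad x_0^{Q'-R}x_1^{Q'-R} \]
belong to $H$. With respect to our basis they are distinct positive words with two syllables, so they do not commute. However, by Lemma \ref{difference} both lie in the cyclic group generated by $x_0^{-R}x_3x_0^R$. This contradiction proves the theorem. \qed

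\section{Power alternatives with no uniform exponent}

\subsection{The construction}

Let $V$ be a finitely presented group having elements of every finite order, for instance Thompson's group $V$ (see \cite{CFP}). The Rips construction \cite{Rips} provides a torsion-free hyperbolic group $E$ and a finitely generated normal subgroup $P\subset E$ with $E/P\cong V$. Set
\[ G=\langle E,s\mid sy=ys,\ y\in P\rangle. \]
This HNN extension of $E$ is torsion-free. It is finitely presented because $P$ is finitely generated.

The subgroup $P$ is normal in $G$. We consider the two homomorphisms
\[ \pi_1:G\to E,\qquad \pi_2:G\to G/P=V*\langle s\rangle, \]
where $\pi_1$ is the retraction killing $s$. Since $\pi_1$ is injective on $P=\ker\pi_2$, the map $(\pi_1,\pi_2)$ is injective.

\begin{lem}\label{cyclic}
Let $C\subset V$ be cyclic and let $\widetilde C$ be its preimage under the retraction $V*\langle s\rangle\to V$ killing $s$. Then $\widetilde C$ is virtually free.
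\end{lem}
\begin{proof}
The kernel of the retraction is free on the elements $gsg^{-1}$, $g\in V$, and $C$ permutes this basis freely by conjugation. Hence $\widetilde C$ is the free product of $C$ with the free group on a set of orbit representatives. It is free when $C$ is infinite. When $C$ is finite the kernel is a free subgroup of finite index.
\end{proof}

\subsection{Proof of Theorem \ref{uniform}}

Let $g,h\in G$. The hyperbolic group $E$ satisfies the power alternative. So for some $D\geq 1$ the elements $\pi_1(g^D)$ and $\pi_1(h^D)$ either freely generate a free group or commute. In the first case $g^D$ and $h^D$ freely generate a free group as well.

In the second case $\pi_1(g^D)$ and $\pi_1(h^D)$ lie in a cyclic subgroup of $E$, because $E$ is torsion-free and hyperbolic. Let $C$ be the image of this subgroup in $V$. Then $\pi_2(g^D)$ and $\pi_2(h^D)$ lie in $\widetilde C$. By Lemma \ref{cyclic} there is a positive multiple $D'$ of $D$ such that $\pi_2(g^{D'})$ and $\pi_2(h^{D'})$ lie in a free group. If they do not commute, they freely generate a free group, and so do $g^{D'}$ and $h^{D'}$. If they commute, then the commutator of $g^{D'}$ and $h^{D'}$ is killed by both $\pi_1$ and $\pi_2$, and hence is trivial. Thus $G$ satisfies the power alternative.

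Now fix any $D\geq 1$, and choose $g\in E$ whose image in $V$ has order $D+1$. The elements $g^D$ and $s^D$ do not commute, as their images in $V*\langle s\rangle$ show. They do not generate a copy of $F_2$ either, since $(g^D)^{D+1}$ belongs to $P$ and so commutes with $s^D$. Therefore $D$ is not a uniform exponent. \qed

\end{document}
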